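\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bV}{\mathbb V}
\newcommand{\bL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.}}

\title{The shape of the large deviation rate function\\ of random walk in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

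\begin{abstract}
Let $I_a$ be the averaged rate function of a random walk in a uniformly elliptic i.i.d.\ environment on $\Z^d$, $d\ge2$. Yilmaz, and Peterson and Zeitouni, described $I_a$ near its zero set under Sznitman's ballisticity condition (T). We describe it on the whole interior of its domain, with no assumption on ballisticity or on the disorder. The function $I_a$ is continuously differentiable away from the origin. At each velocity it either equals its tangent cone at the origin, or is analytic and strictly convex. In the second case we find the exact asymptotics of $P_0(X_n=x)$ and the behavior of the conditioned walk. For generic non-nestling laws, the singular set of $I_a$ consists of the origin and one analytic hypersurface around it, and the averaged and quenched rate functions are both exact cones near the origin.
\end{abstract}

\section{Introduction}

A random walk in random environment (RWRE) has two evident ways of achieving an atypical velocity. It can bias its steps along its whole trajectory, or it can spend a positive fraction of its time in regions that hold it back. The first mechanism should give an analytic and strictly convex rate function, as in Cram\'er's theorem, and the second a linear piece. A basic problem is to decide which of them operates at a given velocity, and whether anything else can happen. At velocity zero, Drewitz, Ram\'irez, Saglietti and Zheng \cite{DRSZ24} exhibited an event of the second kind with the correct exponential rate, on which the walk stays in a region where the environment is nearly periodic.

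This article treats the nonzero velocities. For every uniformly elliptic i.i.d.\ law we show that the averaged rate function has no corner except possibly at the origin. Its linear pieces are radial and are attached to the origin. Everywhere else it is analytic and strictly convex, and the conditioned walk is made of i.i.d.\ pieces with an explicit law. This applies also to walks whose typical behavior is unknown, such as isotropic walks at strong disorder. For generic non-nestling laws we show that there is a linear piece in every direction. It ends at a positive critical speed which depends analytically on the direction. A walk conditioned to be slower moves at the critical speed and waits for the rest of the time.

We recall the earlier work. In dimension one, large deviation principles were proved by Greven and den Hollander \cite{GdH94} and by Comets, Gantert and Zeitouni \cite{CGZ00}, who also studied the linear and strictly convex pieces. In higher dimensions, Zerner \cite{Z98} proved the quenched principle for nestling walks. Varadhan \cite{V03} proved both principles in general, computed the rate at the origin, and showed that the zero set is a point or a segment through the origin. Under condition (T), Yilmaz \cite{Y10} and Peterson and Zeitouni \cite{PZ09} proved that the averaged rate function is analytic and strictly convex on an open set which contains or touches the typical velocity. For nestling walks satisfying (T), \cite{PZ09} also gives differentiability and radial linear pieces near the nonzero points of the zero set. These results perturb the regeneration structure \cite{SZ99} of the unconditioned walk, so they need ballisticity and a small tilt. Comparisons of the two rate functions can be found in \cite{Y11,YZ10,BMRS23}.

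We instead construct a regeneration structure directly at the atypical velocity. Our model is the theory of stretched polymers of Ioffe and Velenik \cite{IV08,IV12}; see also Kosygina and Mountford \cite{KM12}. That theory requires an attractive or a repulsive interaction, and the averaged weights of RWRE are in general neither. The substitute is Varadhan's formula at the origin, which bounds the weight of loops at the optimal exponential rate in \emph{every} environment. We borrow the idea of a last exit decomposition from \cite{IV08}, and we use a counting argument in the spirit of Kesten's pattern theorem \cite{K63}. The passage from a renewal equation to analyticity is as in \cite{Y10}. The use of lattice animals to bound quenched crossing times is due to Sznitman \cite{S95}.

The results are stated in Section~\ref{sec:results}. Section~\ref{sec:renewal} builds the regeneration structure, and Sections~\ref{sec:shape}--\ref{sec:cond} contain the proofs of the three theorems.

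\section{Notation and results}\label{sec:results}

Throughout, $d\ge2$. We write $|x|$ for the Euclidean norm and $|x|_p$ for the $\ell^p$-norm, and set
\[
\bV=\{e\in\Z^d:|e|_1=1\},\quad D=\{v\in\R^d:|v|_1\le1\},\quad \bL=\{(x,n)\in\Z^d\times\Z:|x|_1+n\text{ is even}\}.
\]
An environment $\omega$ assigns a probability vector $(\omega(x,e))_{e\in\bV}$ to each $x\in\Z^d$. Under $\bP$ these vectors are i.i.d., and $\omega(x,e)\ge\kappa$ for some $\kappa>0$. We consider only environments with values in the support $\mathcal S(\bP)$ of $\omega(0,\cdot)$. Under the quenched law $P_{x,\omega}$, the chain $(X_n)$ starts from $x$ and jumps from $y$ to $y+e$ with probability $\omega(y,e)$. The averaged law is $P_x=\bE[P_{x,\omega}]$.

Varadhan \cite{V03} proved that $X_n/n$ satisfies a large deviation principle under $P_0$, and under $P_{0,\omega}$ for a.e.\ $\omega$. The rate functions $I_a\le I_q$ are deterministic, convex, lower semicontinuous, and finite exactly on $D$. He also proved that $I_a(0)=I_q(0)=:I(0)$, where
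\begin{equation}\label{eq:var}
\e^{-I(0)}=\min_{\theta\in\R^d}\ \max_{p\in\mathcal S(\bP)}\ \sum_{e\in\bV}\e^{\theta\cdot e}p(e).
\end{equation}
The minimizer $\theta_*$ is unique by strict convexity. With $\lambda_*=-I(0)$, we thus have
\begin{equation}\label{eq:w}
w(x,e):=\omega(x,e)\,\e^{\theta_*\cdot e-\lambda_*},\qquad \sum_{e\in\bV}w(x,e)\le1 .
\end{equation}

By Varadhan's lemma, $\Lambda(\theta)=\lim_n\frac1n\log E_0[\e^{\theta\cdot X_n}]$ is the convex conjugate of $I_a$. Likewise, the quenched limit $\Lambda_q$ is the conjugate of $I_q$. Both have minimum $\lambda_*$, attained on the compact convex sets
\[
K=\{\Lambda=\lambda_*\}=\partial I_a(0),\qquad K_q=\{\Lambda_q=\lambda_*\}=\partial I_q(0).
\]
Here $\partial f(\cdot)$ is the subdifferential, and $\theta_*\in K\subseteq K_q$. Let $\sigma_K(v)=\max_{\theta\in K}\theta\cdot v$. The function $I(0)+\sigma_K\le I_a$ is the \emph{tangent cone} of $I_a$ at the origin. Define
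\[
\cC=\{v:I_a(v)=I(0)+\sigma_K(v)\}=\bigcup_{\theta\in K}\partial\Lambda(\theta),\qquad \cA=D^\circ\setminus\cC .
\]
Thus $v\in\cC$ if and only if $I_a$ is affine on $[0,v]$. Our main result is the following.

\begin{theorem}\label{thm:shape}
For every uniformly elliptic i.i.d.\ law $\bP$, the following hold.
\begin{itemize}
\item[(i)] $I_a$ is continuously differentiable on $D^\circ\setminus\{0\}$.
\item[(ii)] $\cC$ is a compact subset of $D^\circ$. Every nondegenerate segment of $D^\circ$ on which $I_a$ is affine is contained in $\cC$ and in a line through the origin.
\item[(iii)] On $\cA$, the function $I_a$ is real analytic and has a positive definite Hessian. There is an analytic function $\Phi:\cA\to(0,\infty)$ such that
\[
P_0(X_n=x)=(1+o(1))\,\Phi(x/n)\,n^{-d/2}\,\e^{-nI_a(x/n)}\qquad(n\to\infty),
\]
uniformly over $(x,n)\in\bL$ with $x/n$ in a compact subset of $\cA$.
\item[(iv)] If $\bP$ is invariant under the symmetries of $\Z^d$, then $K=\cC=\{0\}$. Hence $I_a$ is $C^1$ on $D^\circ$, and \emph{(iii)} holds on $D^\circ\setminus\{0\}$.
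\end{itemize}
\end{theorem}

We call $\bP$ \emph{nestling} if the convex hull of the drifts $\sum_ep(e)e$, $p\in\mathcal S(\bP)$, contains the origin; this includes the marginal case. It is equivalent to $\theta_*=0$, and then $I(0)=0$. We call $\bP$ \emph{dissipative} if the inequality in \eqref{eq:w} is strict with positive probability. A non-nestling law is dissipative unless $\mathcal S(\bP)$ lies in the hyperplane section $\{p:\sum_e\e^{\theta_*\cdot e}p(e)=\e^{\lambda_*}\}$ of the simplex. In this sense generic non-nestling laws are dissipative. Finally, condition (T) \cite{S01} means that $X_n\cdot\ell\to\infty$ $P_0$-a.s.\ for some unit vector $\ell$, and that the diameter of the path up to its first regeneration time in direction $\ell$ has an exponential moment.

\begin{theorem}\label{thm:origin}
\begin{itemize}
\item[(i)] Let $\bP$ be dissipative. Then $K$ has nonempty interior and an analytic boundary of positive curvature. There is an analytic function $r_c:S^{d-1}\to(0,1)$ such that
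\[
\cC=\{t\xi:\ \xi\in S^{d-1},\ 0\le t\le r_c(\xi)\}.
\]
The points of $D^\circ$ at which $I_a$ is not analytic are exactly those of $\{0\}\cup\partial\cC$.
\item[(ii)] Let $\bP$ be dissipative, or let it be nestling and satisfy \emph{(T)}. Then $K_q$ has nonempty interior, and $I_q=I(0)+\sigma_{K_q}$ in a neighborhood of the origin.
\end{itemize}
\end{theorem}

To describe the conditioned walk we need some notation for nearest neighbor paths $\gamma=(\gamma_0,\dots,\gamma_n)$. Let $\tau(\gamma)=n$, $\Delta(\gamma)=\gamma_n-\gamma_0$, and
\[
\omega(\gamma)=\prod_{t<n}\omega(\gamma_t,\gamma_{t+1}-\gamma_t),\qquad P(\gamma)=\bE[\omega(\gamma)].
\]
In averaged quantities, paths are identified up to translation. Fix a unit vector $u$, and call $h(x)=u\cdot x$ the \emph{height} of $x$. A time $t\in[0,n]$ is a \emph{cut time} if
\[
h(\gamma_s)<h(\gamma_t)\ \text{ for }s<t,\qquad h(\gamma_s)\ge h(\gamma_t)\ \text{ for }s>t .
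\]
A \emph{bridge} is a path with $n\ge1$ for which $0$ and $n$ are cut times. A \emph{slab} is a bridge with no other cut time. The pieces of any path between consecutive cut times are slabs. Let $\mathcal N_n(\beta)$ be the number of such pieces of $(X_0,\dots,X_n)$ that equal $\beta$. Define a measure on slabs by
\[
Q(\beta)=Q_{\theta,u}(\beta)=P(\beta)\,\e^{\theta\cdot\Delta(\beta)-\Lambda(\theta)\tau(\beta)},
\]
and write $Q[\,\cdot\,]$ for the integral with respect to it.

\begin{theorem}\label{thm:cond}
Let $v\in D^\circ\setminus\{0\}$, $\theta=\nabla I_a(v)$ and $u\cdot v>0$. Let $\bar v=v/\alpha$, with $\alpha\in(0,1]$, be the farthest point of the ray through $v$ at which $\nabla I_a=\theta$. In particular $\alpha=1$ if $v\in\cA$.
\begin{itemize}
\item[(i)] $Q$ is a probability measure, $Q[\tau]<\infty$, and $Q[\Delta]/Q[\tau]=\bar v$.
\item[(ii)] Assume that $\alpha=1$, or that $\bP$ is dissipative and $u$ is the direction of $\theta-\theta_*$. Let $(x_n,n)\in\bL$ with $x_n/n\to v$. Then, for every slab $\beta$,
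\[
\frac{\mathcal N_n(\beta)}n\longrightarrow\alpha\,\frac{Q(\beta)}{Q[\tau]}\qquad\text{in probability under }P_0(\,\cdot\mid X_n=x_n).
\]
\end{itemize}
\end{theorem}

\begin{remark}
Multiply the limit in (ii) by $\tau(\beta)$ or by $\Delta(\beta)$, and sum over $\beta$. This shows that slabs of bounded length account for a fraction $\alpha$ of the time and for all of the displacement. The remaining time yields no displacement on the scale $n$.
\end{remark}

\begin{remark}
Some hypothesis is needed in Theorem~\ref{thm:origin}, since $\cC=\{0\}$ in a deterministic environment. Arbitrarily weak generic disorder, however, turns the rate function of a biased walk into a cone near the origin. We do not decide whether $\cC$ is a neighborhood of the origin for all nestling laws satisfying (T). Nor do we address the regularity of $I_q$ away from the origin.
\end{remark}

Below, $c$ and $C$ denote positive constants whose values may change from line to line.

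\section{Regeneration at atypical velocities}\label{sec:renewal}

\subsection{Weights of paths and bridges}

Fix $\theta\in\R^d$ and a unit vector $u$, and put $\lambda=\Lambda(\theta)$. The \emph{weight} of a path is
\[
W(\gamma)=\bE[W_\omega(\gamma)],\qquad W_\omega(\gamma)=\omega(\gamma)\,\e^{\theta\cdot\Delta(\gamma)-\lambda\tau(\gamma)} .
\]
We regard $W$ as a measure on paths starting from $0$. Its restriction to slabs is $Q$. Let $\hat e\in\bV$ have maximal height, so that $h(\hat e)\ge d^{-1/2}$, and let $\rho$ be the smallest positive value of $h$ on $\bV$. Every bridge has height $h(\Delta)\ge\rho$. Hence the heights of distinct cut times differ by at least $\rho$. Define
\[
F_u(\theta',\lambda')=\sum_{\beta\text{ slab}}P(\beta)\,\e^{\theta'\cdot\Delta(\beta)-\lambda'\tau(\beta)} .
\]

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(a)] $F_u(\theta,\Lambda(\theta))\le1$.
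\item[(b)] The bridges with a given length, or with a given number of slabs, have total weight at most $1$. The bridges whose height lies in a given interval of length $a$ have total weight at most $1+a/\rho$.
\item[(c)] The vectors $(\Delta(\beta),\tau(\beta))$, with $\beta$ a slab, generate the group $\bL$. Some slab has $|\Delta|_1<\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
The parts of a path before and after a cut time jump from disjoint sets of sites, so $P$ factorizes at cut times. Bridges correspond bijectively to nonempty finite sequences of slabs. Hence, for $\lambda'>\lambda$,
\[
\sum_{N\ge1}F_u(\theta,\lambda')^N\le\sum_{n\ge1}E_0[\e^{\theta\cdot X_n-\lambda'n}]<\infty .
\]
Letting $\lambda'\downarrow\lambda$ gives (a). So $Q$ defines a possibly terminating i.i.d.\ sequence of slabs, and (b) follows by counting visits of its partial sums.

For (c), let $e\in\bV$. When $r$ is large, the step sequences $\hat e^{\,r}e\,\hat e^{\,r}$ and $\hat e^{\,2r}$ are both bridges. So the group contains every $(e,1)$, and these vectors generate $\bL$. The steps $\hat e,-\hat e,\hat e,\hat e$ form a slab with $|\Delta|_1<\tau$.
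\end{proof}

Let $v\in\partial\Lambda(\theta)$. We call a sequence $(x_n)$ \emph{admissible} for $v$ if $x_n/n\to v$ and
\begin{equation}\label{eq:adm}
W(\tau=n,\ \Delta=x_n)\ge\e^{-o(n)} .
\end{equation}
Since $I_a(v)=\theta\cdot v-\lambda$, such sequences exist by the large deviation lower bound. If $v\in D^\circ$, then every sequence with $(x_n,n)\in\bL$ and $x_n/n\to v$ is admissible. To see this, apply the lower bound at time $\lfloor(1-\eps)n\rfloor$, use ellipticity for the remaining steps, and let $\eps\downarrow0$.

For $M\in\mathbb N$, we call $t$ an \emph{$M$-cut time} of $\gamma$ if
\[
h(\gamma_s)<h(\gamma_t)\ \text{ for }s<t-M,\qquad h(\gamma_s)\ge h(\gamma_t)\ \text{ for }s>t+M .
\]
At such a time,
\begin{equation}\label{eq:Mcut}
h(\gamma_s)\le h(\gamma_t)+M\ \text{ for all }s\le t,\qquad h(\gamma_s)\ge h(\gamma_t)-M\ \text{ for all }s\ge t .
\end{equation}
Let $N_M(\gamma)$ be the number of $M$-cut times in $[0,\tau(\gamma))$.

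We turn paths into bridges by \emph{padding}. Let $\gamma$ have length $n$, and let $\gamma^{(r)}$ be $\gamma$ with $r$ steps $\hat e$ added at each end. By ellipticity, $W(\gamma^{(r)})\ge\e^{-Cr}W(\gamma)$. The cut times of $\gamma$ in $(0,n)$ correspond exactly to those of $\gamma^{(r)}$ in $(r,r+n)$. If $N_M(\gamma)\ge(1-\delta)n$, there are $M$-cut times within $\delta n+1$ of both ends. By \eqref{eq:Mcut}, for $n>(M+1)/\delta$,
\begin{equation}\label{eq:pad}
N_M(\gamma)\ge(1-\delta)n\ \text{ and }\ r\ge2\sqrt d\,\delta n\quad\Longrightarrow\quad\gamma^{(r)}\text{ is a bridge.}
\end{equation}

\subsection{Regeneration at exposed velocities}

Recall that a point $v$ of a compact convex set $S$ is \emph{exposed} if there is $a\in\R^d$ with $a\cdot(y-v)<0$ for all $y\in S\setminus\{v\}$. Theorem~\ref{thm:shape} rests on the following result.

\begin{proposition}\label{prop:key}
Let $v\ne0$ be an exposed point of $\partial\Lambda(\theta)$, and let $u\cdot v>0$. Then $Q$ is a probability measure, $Q[\tau]<\infty$, and $Q[\Delta]/Q[\tau]=v$. If $(x_n)$ is admissible for $v$, then $\mathcal N_n(\beta)/n\to Q(\beta)/Q[\tau]$ in probability under $P_0(\,\cdot\mid X_n=x_n)$, for every slab $\beta$.
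\end{proposition}

The proof uses two lemmas. The first says that, at velocity $v$, most times are approximate cut times. The second says that a single slab contains few of them.

\begin{lemma}\label{lem:straight}
Under the hypotheses of Proposition~\ref{prop:key}, for every $\delta>0$ there are $M\in\mathbb N$ and $\eps,c>0$ such that, for large $n$,
\[
W\big(\tau=n,\ |\Delta-nv|\le\eps n,\ N_M<(1-\delta)n\big)\le\e^{-cn}.
\]
\end{lemma}

\begin{proof}
\step1 The function $J(y)=I_a(y)-\theta\cdot y+\lambda$ is nonnegative and lower semicontinuous, and it vanishes exactly on $\partial\Lambda(\theta)$. Let $a$ be a large multiple of a vector exposing $v$. By compactness,
\[
g(y)=|y-v|+a\cdot(y-v)-\delta
\]
is then negative on $\partial\Lambda(\theta)$. So $J$ is bounded away from zero on the compact set $\{y\in D:g(y)\ge0\}$. Hence $\eta g\le J$ on $D$ for some $\eta>0$.

For a path $\beta$, put
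\[
\Psi(\beta)=\exp\big\{\eta|\Delta(\beta)-\tau(\beta)v|+\eta\,a\cdot(\Delta(\beta)-\tau(\beta)v)\big\}.
\]
By Varadhan's lemma and the inequality $\eta g\le J$, there is $C_0$ such that
\begin{equation}\label{eq:stem}
\sum_{\tau(\beta)=k}W(\beta)\Psi(\beta)\le C_0\,\e^{2\eta\delta k}\qquad\text{for all }k\ge0 .
\end{equation}
By \eqref{eq:w}, $P_{x,\omega}(X_k=x)\le\e^{\lambda_*k}$ for all $x$, $k$ and $\omega$. Since $J(0)=\lambda-\lambda_*$, the loops of length $k$ at $x$ satisfy, in every environment,
\begin{equation}\label{eq:loop}
\sum_{\beta:x\to x,\ \tau(\beta)=k}W_\omega(\beta)\Psi(\beta)\le\e^{k(-J(0)+\eta g(0)+\eta\delta)}\le\e^{\eta\delta k}.
\end{equation}

\step2 Fix $m\in\mathbb N$. We decompose a path $\gamma$ of length $n$, starting from $t_1=0$. Given $t_i$, let
\[
V_i=\{\gamma_t:\ t_i\le t<t_i+m,\ t\le n\}.
\]
Let $s_i$ be the last time at which $\gamma$ is in $V_i$. Let $r_i$ be the first time from $t_i$ on with $\gamma_{r_i}=\gamma_{s_i}$. If $s_i=n$, stop and put $N=i$. Otherwise put $t_{i+1}=s_i+1$; then $t_{i+1}\ge t_i+m$.

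This splits $\gamma$ into \emph{stems} $\gamma[t_i,r_i]$ of length less than $m$, \emph{loops} $\gamma[r_i,s_i]$, and single \emph{connecting steps}. We have $N\le n/m+1$. The sets $V_i$ are pairwise disjoint, and hence so are the stems. Let $\cD(\gamma)$ be the sum of $|\Delta-\tau v|$ over all these parts. The product of $\Psi$ over the parts is
\[
\exp\{\eta\cD(\gamma)+\eta\,a\cdot(\Delta(\gamma)-nv)\}.
\]

We sum this product against $W$. First fix $N$, the times $t_i,r_i,s_i$, and the stems together with their positions. For fixed $\omega$, bound the transition probabilities of the connecting steps by one, and sum over the loops using \eqref{eq:loop}. Only the stems now depend on $\omega$. They are disjoint, so the expectation factorizes. Next sum over the stems using \eqref{eq:stem}, and over the connecting steps. For given $N$ there are at most $\binom n{N-1}m^N$ choices of the times. So, with $C$ independent of $m$,
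\[
\sum_{\tau(\gamma)=n}W(\gamma)\,\e^{\eta\cD(\gamma)+\eta a\cdot(\Delta(\gamma)-nv)}
\le\e^{2\eta\delta n}\sum_{N\le n/m+1}\binom n{N-1}(Cm)^N\le\e^{3\eta\delta n}.
\]
The last inequality holds for large $n$ once $m$ is fixed large enough. Choose $\eps$ with $\eps|a|\le\delta$. Then
\begin{equation}\label{eq:defect}
W\big(\tau=n,\ |\Delta-nv|\le\eps n,\ \cD>5\delta n\big)\le\e^{-\eta\delta n}.
\end{equation}

\step3 Let $b=u\cdot v$, so that $0<b\le|v|\le1$, and take $M\ge8m/b$. A time which is not an $M$-cut time is an endpoint of an interval $[s,t]$ with $t-s>M$ and $h(\gamma_t)\le h(\gamma_s)$. Such an interval satisfies
\[
b(t-s)\le|\gamma_t-\gamma_s-(t-s)v| .
\]
By the Vitali covering lemma there are disjoint intervals of this kind whose total length $l$ satisfies $n-N_M\le4l$.

We sum the last display over these intervals and use the triangle inequality. There are at most $l/M$ intervals, and each meets at most two stems without containing them. Each such stem contributes at most $2m$. Whole stems and connecting steps contribute at most their terms in $\cD$. A loop of length $k$ contributes at most $2k$ in total, and its term in $\cD$ is $k|v|$. Therefore
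\[
bl\le\frac{2\cD}b+\frac{4ml}M\le\frac{2\cD}b+\frac{bl}2 .
\]
Thus $n-N_M\le16\,\cD/b^2$. By \eqref{eq:defect}, the lemma holds with $80\delta/b^2$ in place of $\delta$. This suffices, since $\delta$ is arbitrary.
\end{proof}

\begin{lemma}\label{lem:surgery}
For all $\theta$, $u$ and $M$ there are $c,C>0$ such that $Q(N_M\ge j)\le C\e^{-cj}$ for all $j$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a slab of length $n$ with $N_M(\gamma)\ge j$. Select $j'=\lfloor(j-1)/(2M+1)\rfloor$ of its $M$-cut times in $(0,n)$, at mutual distances greater than $2M$. Let $t_1<\dots<t_k$ be any $k\ge1$ of the selected times, and put $t_0=0$ and $t_{k+1}=n$. Fix $r$ with $r\,h(\hat e)>M$. Construct $\gamma'$ by inserting a run of $2r$ steps $\hat e$ at each of $t_1,\dots,t_k$. Then $\gamma'$ is a bridge. By \eqref{eq:Mcut}, the midpoint of each run is a cut time of $\gamma'$.

We first compare weights. Discard the steps of $\gamma$ taken at times within distance $M$ of one of $t_1,\dots,t_k$. The remaining steps between $t_i$ and $t_{i+1}$ are taken from heights in $[h(\gamma_{t_i}),h(\gamma_{t_{i+1}}))$. So these $k+1$ groups of steps use disjoint sets of sites. The same holds in $\gamma'$, where the $i$th group is translated by $2ri\hat e$. Every other step has transition probability in $[\kappa,1]$. Hence $P(\gamma')\ge\kappa^{(2M+1+2r)k}P(\gamma)$, and so
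\[
W(\gamma')\ge c^kW(\gamma).
\]

Next we count the cut times of $\gamma'$. Suppose that $s\in(t_i,t_{i+1})$ becomes a cut time of $\gamma'$. It is not a cut time of $\gamma$, and $\gamma[t_i,t_{i+1}]$ is translated rigidly. So one of the following holds:
\begin{itemize}
\item $h(\gamma_{s'})\ge h(\gamma_s)$ for some $s'<t_i$. Then $i\ge1$, and $|h(\gamma_s)-h(\gamma_{t_i})|\le M$ by \eqref{eq:Mcut}.
\item $h(\gamma_{s'})<h(\gamma_s)$ for some $s'>t_{i+1}$. Then $i<k$, and $|h(\gamma_s)-h(\gamma_{t_{i+1}})|\le M$ by \eqref{eq:Mcut}.
\end{itemize}
Thus every interior cut time of $\gamma'$ has height within $M+r$ of the height of a midpoint. Heights of cut times are $\rho$-separated, so $\gamma'$ has at most $Ck$ cut times.

The pair $(\gamma,\{t_1,\dots,t_k\})$ is determined by $\gamma'$ and the set of midpoints. So each $\gamma'$ arises from at most $2^{Ck}$ pairs. By Lemma~\ref{lem:basic}(b),
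\[
(j'/k)^k\,c^k\,Q(N_M\ge j)\le\binom{j'}k c^k\,Q(N_M\ge j)\le Ck\,2^{Ck}.
\]
Taking $k=\lfloor j'/C'\rfloor$ with $C'$ large gives $Q(N_M\ge j)\le\e^{-k}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
\step1 Let $(x_n)$ be admissible, and let $\nu_n$ be the law of $\gamma=(X_0,\dots,X_n)$ under $P_0(\,\cdot\mid X_n=x_n)$. By \eqref{eq:adm}, $\nu_n\le\e^{o(n)}W$. By Lemma~\ref{lem:straight} and \eqref{eq:pad}, there are integers $r_n=o(n)$ such that $\hat\gamma=\gamma^{(r_n)}$ is a bridge with probability tending to one. On this event let $\beta_1,\dots,\beta_N$ be its slabs; note that $N\le2n$. Each possible outcome has probability at most
\begin{equation}\label{eq:dom}
\e^{o(n)}W(\hat\gamma)=\e^{o(n)}\prod_{i\le N}Q(\beta_i).
\end{equation}
So any set of outcomes of exponentially small weight has vanishing probability.

\step2 Fix $\delta\in(0,1/6)$, and take $M$ from Lemma~\ref{lem:straight}. An $M$-cut time of $\hat\gamma$ is an $M$-cut time of the slab containing it. So that lemma, applied to $\hat\gamma$, gives
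\[
\sum_i\big(\tau(\beta_i)-N_M(\beta_i)\big)\le2\delta n
\]
with probability tending to one. By Lemmas~\ref{lem:basic}(a) and~\ref{lem:surgery} and dominated convergence, there are $c>0$ and $A$ such that
\[
Q[\exp(cN_M\mathbf 1_{\{\tau>A\}})]\le\e^{c\delta/4}.
\]
Hence, for each $N\le2n$, the sequences with $\sum_iN_M(\beta_i)\mathbf 1_{\{\tau(\beta_i)>A\}}>\delta n$ have $Q^{\otimes N}$-mass at most $\e^{-c\delta n/2}$. Consequently, with probability tending to one,
\begin{equation}\label{eq:long}
\sum_i\tau(\beta_i)\mathbf 1_{\{\tau(\beta_i)>A\}}\le3\delta n,\qquad\text{and therefore}\qquad N\ge\frac n{2A}.
\end{equation}
If $Q$ had total mass less than one, the second inequality would contradict \eqref{eq:dom}. So $Q$ is a probability measure.

\step3 By Hoeffding's inequality and \eqref{eq:dom}, each slab $\beta$ occurs $NQ(\beta)+o(n)$ times among the $\beta_i$. Here and below the errors are in probability. Together with \eqref{eq:long}, this gives, for every $A'\ge A$,
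\[
\big|N\,Q[\tau;\tau\le A']-n\big|\le3\delta n+o(n),\qquad
\big|N\,Q[\Delta;\tau\le A']-nv\big|\le3\delta n+o(n).
\]
Since $N\ge n/(2A)$, the first bound yields $Q[\tau]\le3A<\infty$. Now let $A'\to\infty$ and then $\delta\to0$. We obtain $N/n\to1/Q[\tau]$ and $Q[\Delta]/Q[\tau]=v$. The lists of slabs of $\gamma$ and $\hat\gamma$ differ in at most $2r_n+2$ entries, which gives the last assertion.
\end{proof}

\section{Proof of Theorem \ref{thm:shape}}\label{sec:shape}

\subsection{Proof of parts (i) and (ii)}

Let $v,v'$ be nonzero exposed points of $\partial\Lambda(\theta)$. Unless they point in opposite directions, some $u$ has $u\cdot v>0$ and $u\cdot v'>0$. Proposition~\ref{prop:key} then gives $v=Q[\Delta]/Q[\tau]=v'$. The same formula and Lemma~\ref{lem:basic}(c) show that $v\in D^\circ$. A compact convex set is the closed convex hull of its exposed points, by Straszewicz's theorem. Also, $0\in\partial\Lambda(\theta)$ if and only if $\theta\in K$. We conclude that $\partial\Lambda(\theta)\subset D^\circ$, and that
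\begin{equation}\label{eq:dich}
\partial\Lambda(\theta)\text{ is }
\begin{cases}
\text{a single nonzero point,}&\text{if }\theta\notin K,\\
\text{a possibly degenerate segment containing }0,&\text{if }\theta\in K .
\end{cases}
\end{equation}

The set $\cC$ is closed because $I_a$ is lower semicontinuous, so it is a compact subset of $D^\circ$. Suppose that $I_a$ is affine on a segment of $D^\circ$, and let $\theta$ be a subgradient at its midpoint. Then the segment is contained in $\partial\Lambda(\theta)$. So \eqref{eq:dich} proves (ii).

For (i), let $y\in D^\circ\setminus\{0\}$ and $\theta,\theta'\in\partial I_a(y)$. Let $u=y/|y|$, and let $v$ be the farthest point of $\partial\Lambda(\theta)$ on the ray through $y$. It is exposed, by \eqref{eq:dich}. If $v\ne y$, then $I_a$ is affine on $[0,v]$, and $y$ is interior to this segment. In either case $\theta'\in\partial I_a(v)$, and so $\Lambda(\theta')-\Lambda(\theta)=(\theta'-\theta)\cdot v$. By Proposition~\ref{prop:key}, the variable
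\[
Z=(\theta'-\theta)\cdot(\Delta-\tau v)
\]
has mean zero under the probability measure $Q_{\theta,u}$. By Lemma~\ref{lem:basic}(a),
\[
Q_{\theta,u}[\e^Z]=F_u(\theta',\Lambda(\theta'))\le1 .
\]
Jensen's inequality forces $Z=0$ on every slab, and Lemma~\ref{lem:basic}(c) gives $\theta'=\theta$. Thus $I_a$ is differentiable on $D^\circ\setminus\{0\}$. Being convex, it is $C^1$ there. \qed

\subsection{Proof of part (iii)}

\begin{lemma}\label{lem:gap}
Let $\theta\notin K$, $v=\nabla\Lambda(\theta)$ and $u\cdot v>0$. The paths of length $n$ with no cut time in $(0,n)$ have total weight at most $C\e^{-cn}$.
\end{lemma}

\begin{proof}
Since $\partial\Lambda(\theta)=\{v\}$, the large deviation upper bound shows that $W(\tau=n,\,|\Delta-nv|>\eps n)$ decays exponentially for every $\eps>0$. So Lemma~\ref{lem:straight} holds without the restriction on $\Delta$. Taking $\delta=1/2$ there and using Lemma~\ref{lem:surgery}, we get $Q(\tau\ge n)\le C\e^{-c_1n}$ for some $c_1>0$.

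Now let $\delta$ be small, and put $r=\lceil2\sqrt d\,\delta n\rceil$. It suffices to consider paths $\gamma$ as in the statement with $N_M\ge(1-\delta)n$. By \eqref{eq:pad}, $\gamma^{(r)}$ is a bridge of length $n+2r\le2n$, and it contains a slab of length at least $n$. By Lemma~\ref{lem:basic}(b), such bridges have total weight at most $Cn^2\e^{-c_1n}$. So the paths $\gamma$ have total weight at most $Cn^2\e^{Cr-c_1n}$. This decays exponentially when $\delta$ is small.
\end{proof}

Fix $\theta_0\notin K$ and $u$ with $u\cdot\nabla\Lambda(\theta_0)>0$. By \eqref{eq:dich} and convexity, $\nabla\Lambda$ is continuous off $K$. So Proposition~\ref{prop:key} gives
\[
F_u(\theta,\Lambda(\theta))=1\qquad\text{for all }\theta\text{ near }\theta_0 .
\]
By Lemma~\ref{lem:gap}, $F_u$ is analytic near $(\theta_0,\Lambda(\theta_0))$. Its derivative in the second variable is $-Q[\tau]\ne0$. The implicit function theorem shows that $\Lambda$ is analytic near $\theta_0$. Differentiating twice gives, with $v=\nabla\Lambda(\theta)$,
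\[
\nabla^2\Lambda(\theta)=Q\big[(\Delta-\tau v)(\Delta-\tau v)^{\mathsf T}\big]\big/Q[\tau].
\]
This matrix is positive definite by Lemma~\ref{lem:basic}(c). By part (i) and \eqref{eq:dich}, $\nabla\Lambda$ is a bijection from $\R^d\setminus K$ onto $\cA$, with inverse $\nabla I_a$. Hence $I_a$ is analytic on $\cA$, with positive definite Hessian.

It remains to prove the asymptotics. Split each path at its interior cut times. For $\zeta\in\mathbb C^d$ and small $|z|$, this gives
\[
\sum_{n\ge1}E_0[\e^{\zeta\cdot X_n}]\,z^n=B_0(\zeta,z)+\frac{B_1(\zeta,z)B_2(\zeta,z)}{1-B(\zeta,z)} .
\]
The four functions are sums of $P(\gamma)\e^{\zeta\cdot\Delta}z^\tau$ over paths of positive length with no interior cut time. The sum $B_0$ runs over all such paths, $B_1$ over those whose last time is a cut time, $B_2$ over those whose first time is a cut time, and $B$ over slabs. By Lemma~\ref{lem:gap}, they are analytic for $\operatorname{Re}\zeta$ near $\theta_0$ and $|z|<\e^{c-\Lambda(\theta_0)}$.

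Write $\zeta=\theta+i\xi$ with $\xi\in(\R/2\pi\Z)^d$, and let $\boldsymbol\pi=(\pi,\dots,\pi)$. Since $Q_{\theta,u}$ is a probability measure, Lemma~\ref{lem:basic}(c) shows that the only zeros of $1-B$ with $|z|\le\e^{-\Lambda(\theta)}$ are
\[
(\xi,z)=(0,\e^{-\Lambda(\theta)})\qquad\text{and}\qquad(\xi,z)=(\boldsymbol\pi,-\e^{-\Lambda(\theta)}).
\]
Both are simple in $z$. By the residue theorem and compactness, uniformly for $\theta$ near $\theta_0$ and $\xi$ near $0$,
\[
E_0[\e^{\zeta\cdot X_n}]=\varphi(\zeta)\,\e^{n\Lambda(\zeta)}+O(\e^{n(\Lambda(\theta)-c)}).
\]
Here $\Lambda$ is continued analytically, $\varphi$ is analytic, and $\varphi(\theta)=(B_1B_2)(\theta,\e^{-\Lambda(\theta)})/Q[\tau]>0$. For $\xi$ away from $0$ and $\boldsymbol\pi$, only the error term is present.

Now take $\theta=\nabla I_a(x/n)$ in the inversion formula
\[
P_0(X_n=x)=(2\pi)^{-d}\int\e^{-\zeta\cdot x}\,E_0[\e^{\zeta\cdot X_n}]\,d\xi .
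\]
For $(x,n)\in\bL$, the neighborhoods of $0$ and $\boldsymbol\pi$ contribute equally. Near $\xi=0$,
\[
\Lambda(\zeta)-\zeta\cdot x/n=-I_a(x/n)-\tfrac12\,\xi\cdot\nabla^2\Lambda(\theta)\xi+O(|\xi|^3).
\]
Rescaling $\xi$ by $\sqrt n$ and using dominated convergence gives the claim near $\nabla\Lambda(\theta_0)$, with
\[
\Phi(x/n)=2\varphi(\theta)\big/\sqrt{(2\pi)^d\det\nabla^2\Lambda(\theta)} .
\]
A finite covering extends it to compact subsets of $\cA$. \qed

\subsection{Proof of part (iv)}

An invariant law has zero mean drift, so it is nestling. For nestling laws, Zerner \cite{Z98} constructed exponents $\mu_\lambda(x)$, for $\lambda\ge0$ and $x\in\R^d$, which are jointly continuous, concave in $\lambda$, and positively homogeneous in $x$. They satisfy
\[
I_q(x)=\sup_{\lambda\ge0}\big(\mu_\lambda(x)-\lambda\big),\qquad -\log P_{0,\omega}(X\text{ visits }x)=\mu_0(x)+o(|x|)\quad\bP\text{-a.s.}
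\]

Suppose that $K\ne\{0\}$. Being convex and invariant, $K$ then contains a ball around $0$. So $I_q(x)\ge I_a(x)\ge c|x|$, and
\[
\mu_0(x)=\lim_{t\downarrow0}\ \sup_{\lambda\ge0}\big(\mu_\lambda(x)-\lambda/t\big)=\lim_{t\downarrow0}I_q(tx)/t\ge c|x| .
\]
The walk would then visit finitely many sites, which contradicts ellipticity. Thus $K=\{0\}$. The set $\cC=\partial\Lambda(0)$ is invariant, and it lies in a line by \eqref{eq:dich}. As $d\ge2$, it equals $\{0\}$. \qed

\section{Proof of Theorem \ref{thm:origin}}\label{sec:origin}

\subsection{Slabs at the critical tilts}

Let $\rad(\gamma)=\max_t|\gamma_t-\gamma_0|_\infty$ be the \emph{radius} of $\gamma$. For $\theta\in K$, the following estimate takes the place of Lemma~\ref{lem:gap}.

\begin{proposition}\label{prop:crit}
Let $\bP$ be dissipative, let $\theta\in K\setminus\{\theta_*\}$, and let $u$ be the direction of $\theta-\theta_*$. Then $Q[\tau\,\e^{c\rad}]<\infty$ for some $c>0$.
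\end{proposition}

By \eqref{eq:w}, $w$ is the kernel of a \emph{killed walk}, and $w\ge\kappa_*$ for some $\kappa_*>0$. Define $w(\gamma)$ in the same way as $\omega(\gamma)$, and put
\[
G_r(z)=\sum_{\gamma:\ \gamma_0=z,\ \rad(\gamma)=r}(1+\tau(\gamma))\,w(\gamma).
\]
This depends only on the environment in the box $\mathrm B(z,r)=\{x:|x-z|_\infty\le r\}$. From any site of this box, the killed walk exits within $r+1$ steps with probability at least $\kappa_*^{r+1}$. Hence
\begin{equation}\label{eq:det}
G_r(z)\le\e^{C(r+1)}\qquad\text{in every environment.}
\end{equation}

\begin{lemma}\label{lem:killed}
Let $\bP$ be dissipative, and let $\Gamma>0$ be arbitrary.
\begin{itemize}
\item[(a)] For every $\eps>0$ and all large $r$, the contribution to $\bE[G_r(0)]$ of the paths with $\tau>\e^{\eps r}$ is at most $\e^{-\Gamma r}$.
\item[(b)] There are $c_0>0$ and $r_0\ge1$ such that $\bP(G_r(0)>\e^{-c_0r})\le\e^{-\Gamma r}$ for all $r\ge r_0$.
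\end{itemize}
\end{lemma}

\begin{proof}
Call $x$ \emph{absorbing} if $\sum_ew(x,e)\le1-\eps_0$. Choose $\eps_0>0$ so that this has probability $p>0$.

(a) Let $l=\lfloor\eps'r\rfloor$. Outside an event of probability $Cr^d(1-p)^{l^d}$, every site of $\mathrm B(0,r)$ is within $\ell^\infty$-distance $l$ of an absorbing site. From each such site, the walk then dies within $dl+1$ steps with probability at least $\eps_0\kappa_*^{dl}$. So, for $\eps'$ small, it survives $t$ steps inside the box with probability at most $2\exp(-t\e^{-\eps r/2})$. The sum over $t>\e^{\eps r}$, with the factor $1+t$, is doubly exponentially small in $r$. On the exceptional event use \eqref{eq:det}. Since $d\ge2$, its probability decays faster than any exponential in $r$.

(b) Tile $\Z^d$ by cubes of side $R$, and call a cube \emph{empty} if it has no absorbing site. Let $k=\lfloor r/R\rfloor$. There are at most $C^k$ connected sets of $k$ cubes containing the cube of the origin. The probability that one of them has at least $k/2$ empty cubes is at most $(2C)^k(1-p)^{R^dk/2}$. Fix $R$ so that this is at most $\e^{-2\Gamma r}$ for large $r$.

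Outside this event, a path reaching radius $r$ visits at least $k/2$ nonempty cubes. From a nonempty cube, the walk dies within $dR+1$ steps with probability at least $\eps_0\kappa_*^{dR}$. Apply the Markov property at successive visits to nonempty cubes which are at least $dR+1$ steps apart. This shows that the walk reaches radius $r$ with probability at most $\e^{-4c_0r}$, for some $c_0>0$. So the paths with $\tau\le\e^{c_0r}$ contribute at most $\frac12\e^{-c_0r}$ to $G_r(0)$. For the other paths use Markov's inequality and (a), with a larger $\Gamma$.
\end{proof}

Taking $\Gamma$ large in (b) and using \eqref{eq:det}, we obtain in the dissipative case
\begin{equation}\label{eq:mom}
\|G_r(0)\|_{L^{d+1}(\bP)}\le C\e^{-cr}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:crit}]
Put $a=|\theta-\theta_*|$. Since $\Lambda(\theta)=\lambda_*$,
\begin{equation}\label{eq:tilt}
W_\omega(\gamma)=w(\gamma)\,\e^{a\,h(\Delta(\gamma))}.
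\end{equation}

\step1 A bridge ends with a first visit to a site. So the total $w$-weight of the bridges from $0$ with exactly $j+1$ sites is at most the probability that the killed walk visits $j+1$ sites. In particular it is at most one. Its mean is at most $\bar w^{\,j}$, where $\bar w=\bE\sum_ew(0,e)<1$, because the walk must survive its first step from each new site.

By \eqref{eq:tilt}, for $C_1$ large, the bridges with $j$ sites and height at most $1+j/C_1$ therefore have weight at most $C\e^{-cj}$. Let $\mathcal B_L$ be the set of slabs with height in $[L,L+1)$ and at most $C_1L$ sites. In Steps 2 and 3 we prove that
\begin{equation}\label{eq:BL}
Q(\mathcal B_L)\le C\e^{-cL}.
\end{equation}
The two bounds show that the number of sites has an exponential tail under $Q$. Hence $Q(\rad=r)\le C\e^{-c_2r}$ for some $c_2>0$. Split according to whether $\tau\le\e^{c_2r/2}$, and use Lemma~\ref{lem:killed}(a) and \eqref{eq:tilt}. This gives $Q[\tau;\rad=r]\le C\e^{-c_2r/2}$, which proves the proposition.

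\step2 Let $\Gamma$ be large, and take $c_0$ and $r_0$ from Lemma~\ref{lem:killed}(b). Call $z$ \emph{good} if $G_r(z)\le\e^{-c_0r}$ for all $r\ge r_0$. For $\gamma\in\mathcal B_L$ and $l=1,\dots,L$, let $T_l$ be the first time at which the height is at least $l$. Put $z_l=\gamma_{T_l}$, so that $h(z_l)\in[l,l+1)$. Let $\mathcal E_L$ be the event that, for some $\gamma\in\mathcal B_L$, at least $L/2$ of the $z_l$ are not good.

On $\mathcal E_L$, each of these points is the center of a box whose radius $r\ge r_0$ has $G_r>\e^{-c_0r}$. A box of radius $3r$ contains at most $8\sqrt d\,r$ of the $z_l$. By the Vitali lemma, there is a disjoint subfamily of these boxes whose radii sum to at least $L/(16\sqrt d)$. Their centers lie in a connected set of at most $C_1L$ sites containing $0$, and there are at most $C^{C_1L}$ such sets. Disjoint boxes are independent, so
\[
\bP(\mathcal E_L)\le C^{C_1L}\,\e^{-\Gamma L/(32\sqrt d)}\Big(1+\sum_{r\ge1}\e^{-\Gamma r/2}\Big)^{C_1L}.
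\]
Fix $\Gamma$ so that this is at most $\e^{-(a+1)L}$. By Step 1, $W_\omega(\mathcal B_L)\le C_1L\,\e^{a(L+1)}$ in every environment. So the contribution of $\mathcal E_L$ to $Q(\mathcal B_L)$ is exponentially small.

\step3 Let $H\ge2$ be a large integer, and put $c'=c_0/(4\sqrt d)$ and $M=\lceil\e^{c'H}\rceil$. By Lemma~\ref{lem:surgery}, we may discard the slabs for which at least $L/4$ of the $T_l$ are $M$-cut times. Consider a remaining slab $\gamma$, and let $\omega\notin\mathcal E_L$. Then for at least $L/4$ levels $l$, the site $z_l$ is good and $T_l$ is not an $M$-cut time. For large $L$, we can choose $k=\lfloor L/(8H)\rfloor$ such levels $l_1<\dots<l_k$ with $l_{j+1}-l_j\ge H$, where $l_{k+1}=L$.

Put $t_j=T_{l_j}$ for $j\le k$, and $t_{k+1}=\tau(\gamma)$. Let $s_j$ be the last time in $[t_j,t_{j+1})$ at which the height is at most $h(\gamma_{t_j})$. Split $\gamma$ into
\[
\beta_0=\gamma[0,t_1],\qquad\chi_j=\gamma[t_j,s_j],\qquad\beta_j=\gamma[s_j,t_{j+1}]\qquad(1\le j\le k).
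\]
Each $\beta_j$ is a bridge, and its height lies in an interval of length $3$ determined by the levels. For $j\ge1$, all steps of $\beta_j$ but the first are taken from heights in $(h(\gamma_{t_j}),h(\gamma_{t_{j+1}}))$. By independence and ellipticity,
\begin{equation}\label{eq:fact}
\bE\Big[\prod_{j=0}^kW_\omega(\beta_j)\Big]\le\kappa^{-k}\prod_{j=0}^kW(\beta_j).
\end{equation}

Each $\chi_j$ starts at a good site and gains no height, so $W_\omega(\chi_j)\le w(\chi_j)$. Put $\psi(\chi)=(1+\tau(\chi))\,\e^{c_0\rad(\chi)/2}$. For good $z$ and any $y$, we have, using \eqref{eq:det} for $r<r_0$,
\begin{equation}\label{eq:hair}
\sum_{\chi:z\to z+y}w(\chi)\psi(\chi)\le\sum_{r\ge|y|_\infty}\e^{c_0r/2}G_r(z)\le C\e^{-c_0|y|_\infty/2}.
\end{equation}

The time $t_j$ is a strict record of the height but not an $M$-cut time. So $\gamma$ goes below $h(\gamma_{t_j})$ after time $t_j+M$. If this happens during $\chi_j$, then $\tau(\chi_j)>M$. Otherwise it happens during some $\chi_i$ with $i>j$, and then $\sqrt d\,\rad(\chi_i)\ge(i-j)H/2$. A given $\chi_i$ accounts in this second way for at most $2\sqrt d\,\rad(\chi_i)/H$ indices $j$. Therefore
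\[
\sum_{j=1}^k\Big(H\mathbf 1_{\{\tau(\chi_j)>M\}}+2\sqrt d\,\rad(\chi_j)\Big)\ge Hk,
\qquad\text{and so}\qquad\e^{-c'Hk}\prod_{j=1}^k\psi(\chi_j)\ge1 .
\]

Insert this last factor into the sum over $\gamma$. Fix the levels, and the bridges together with their positions. Sum over the $\chi_j$ using the deterministic bound \eqref{eq:hair}, and take the expectation using \eqref{eq:fact}. Then sum over the displacements of the $\chi_j$, over the bridges using Lemma~\ref{lem:basic}(b), and over the levels. The result is at most
\[
\binom LkC^{k}\e^{-c'Hk}\le\big(CH\e^{-c'H}\big)^k,
\]
with $C$ independent of $H$. Choosing $H$ large proves \eqref{eq:BL}.
\end{proof}

\subsection{Proof of part (i)}

By \eqref{eq:mom}, for $\theta$ near $\theta_*$,
\begin{equation}\label{eq:interior}
\sum_nE_0[\e^{\theta\cdot X_n-\lambda_*n}]\le\sum_r\e^{\sqrt d\,|\theta-\theta_*|r}\,\bE[G_r(0)]<\infty .
\end{equation}
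So $\theta_*$ is an interior point of $K$. Fix $\theta_0\in\partial K$, and let $u$ be the direction of $\theta_0-\theta_*$. By Proposition~\ref{prop:crit}, the functions
\[
f(\theta)=F_u(\theta,\lambda_*),\qquad g(\theta)=\sum_{\beta\text{ slab}}\tau(\beta)P(\beta)\,\e^{\theta\cdot\Delta(\beta)-\lambda_*\tau(\beta)}
\]
are finite and analytic in a neighborhood $U$ of $\theta_0$.

Let $\theta\in U\setminus K$ and $v=\nabla\Lambda(\theta)$. By convexity, $(\theta-\theta')\cdot v>0$ for all $\theta'\in K$. Since $K$ contains a ball around $\theta_*$, this gives $(\theta-\theta_*)\cdot v\ge c|v|$. So $u\cdot v>0$, provided that $U$ is small. Proposition~\ref{prop:key} yields $f(\theta)>F_u(\theta,\Lambda(\theta))=1$. On $K$ we have $f\le1$, by Lemma~\ref{lem:basic}(a). Thus
\[
K\cap U=\{\theta\in U:f(\theta)\le1\}.
\]
Now $u\cdot\nabla f>0$, and $\nabla^2f$ is positive definite by Lemma~\ref{lem:basic}(c). So $\partial K$ is analytic and has positive curvature.

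For $\theta\in\partial K\cap U$, put $\bar v(\theta)=\nabla f(\theta)/g(\theta)\ne0$. Off $K$ we have $\nabla\Lambda=Q[\Delta]/Q[\tau]$. By dominated convergence, $\nabla\Lambda(\theta')\to\bar v(\theta)$ as $\theta'\to\theta$ from outside $K$. Hence $\bar v(\theta)\in\partial\Lambda(\theta)$. The set $\partial\Lambda(\theta)$ lies on the outer normal ray of $K$ at $\theta$, and its nonzero endpoint is $\bar v(\theta)$ by Proposition~\ref{prop:key}. Consequently
\[
\cC=\bigcup_{\theta\in\partial K}[0,\bar v(\theta)].
\]

The Gauss map of $\partial K$ has an analytic inverse $\xi\mapsto\theta(\xi)$. So $r_c(\xi)=|\bar v(\theta(\xi))|$ is analytic and positive, and $r_c<1$ because $\cC\subset D^\circ$. Also, $\sigma_K(v)=v\cdot\theta(v/|v|)$ is analytic for $v\ne0$. Together with Theorem~\ref{thm:shape}(iii), this shows that $I_a$ is analytic off $\{0\}\cup\partial\cC$. It is not differentiable at $0$, since $K$ is not a point. It is not analytic on $\partial\cC$, since along each ray it is affine up to $\partial\cC$ and strictly convex beyond. \qed

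\subsection{Proof of part (ii)}

\step1 We first find $\theta_0$ such that \eqref{eq:mom} holds when $G_r$ is defined from the weights
\[
w_0(\gamma)=\omega(\gamma)\,\e^{\theta_0\cdot\Delta(\gamma)-\lambda_*\tau(\gamma)}
\]
in place of $w$. In the dissipative case take $\theta_0=\theta_*$.

In the nestling case $\lambda_*=0$, and we take $\theta_0=-\eps\ell$, where (T) holds in direction $\ell$. We use the following facts from \cite{SZ99,S01}. The pieces of the walk between regeneration times are independent under $P_0$, and identically distributed after the first. Each advances by at least a fixed amount in direction $\ell$. Their diameters have an exponential moment and, as $d\ge2$, their durations have moments of all orders.

It follows that the exit time $T$ from $\mathrm B(0,r)$ satisfies $\|T\|_{L^q(P_0)}\le C_q(r+1)$ for all $q$. Also, outside an event $E_r$ of probability $C\e^{-cr}$, the walk regenerates at least $cr$ times before reaching radius $r$. It then stays in $\{x\cdot\ell\ge cr\}$. Hence
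\[
G_r(0)\le E_{0,\omega}\big[T^2\big(\e^{-\eps cr}+\e^{\eps\sqrt d\,r}\mathbf 1_{E_r}\big)\big].
\]
For small $\eps$, the inequalities of Jensen and Cauchy--Schwarz give \eqref{eq:mom}. In both cases, the argument of \eqref{eq:interior} shows that $\theta_0$ is interior to $K$, and so to $K_q$.

\step2 For $m\ge0$, let
\[
Y_m(z)=\sum_{\gamma:\ \gamma_0=z,\ \tau(\gamma)\ge m}(1+\tau(\gamma))\,w_0(\gamma).
\]
For a nonnegative field $Y$, let $Y^*(k)$ be the maximum of its sum over connected sets of at most $k$ sites containing $0$. For i.i.d.\ fields, Martin \cite{M02} proved that
\[
\bE[Y^*(k)]\le C_d\,k\int_0^\infty\bP(Y(0)>t)^{1/d}\,dt ,
\]
which is at most $Ck\|Y(0)\|_{L^{d+1}}$. Split $Y_m$ according to the radius $r$ of the path. The $r$th term is at most $G_r$, and it is i.i.d.\ on each of the $(2r+1)^d$ cosets of $(2r+1)\Z^d$. Apply Martin's bound to each coset, filling the other sites with independent copies. By \eqref{eq:mom} and dominated convergence,
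\[
\bE[Y_m^*(k)]\le a_mk,\qquad\text{where }a_0<\infty\text{ and }\lim_{m\to\infty}a_m=0 .
\]
Put $\delta=1/(32a_0)$, fix $m\ge1$ with $a_m\le1/(8\e)$, and let $k=\lfloor\delta n/m\rfloor$. By Markov's inequality, for large $n$ the event
\begin{equation}\label{eq:animal}
Y_0^*(\delta n+1)\le n/4,\qquad Y_m^*(km+1)\le km/\e
\end{equation}
has probability at least $1/2$. So with positive probability it occurs for infinitely many $n$.

Now let $v\in D^\circ$ and $\theta\in\partial I_q(v)$, and suppose that $a:=\Lambda_q(\theta)-\lambda_*>0$. We will show that
\begin{equation}\label{eq:speed}
(\theta-\theta_0)\cdot v\ge\delta/m .
\end{equation}
The subgradients of $I_q$ are bounded near the origin, so \eqref{eq:speed} fails for small $v$. For such $v$ we then have $\partial I_q(v)\subseteq K_q$, that is, $I_q(v)=I(0)+\sigma_{K_q}(v)$, as claimed.

In the rest of the proof, define $W_\omega$ with $\lambda=\Lambda_q(\theta)$. By the quenched large deviation principle, almost surely,
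\begin{equation}\label{eq:qlow}
W_\omega(\tau=n,\ |\Delta-nv|\le\eps n)\ge\e^{-o(n)}\ \text{ for all }\eps>0,\qquad\sum_{\gamma:\ \gamma_0=0}W_\omega(\gamma)\,\e^{-a\tau(\gamma)}<\infty .
\end{equation}
Fix $\omega$ satisfying \eqref{eq:qlow}, and let $n\to\infty$ along values for which \eqref{eq:animal} holds.

\step3 The paths with loop erasure $\pi=(\pi_0,\dots,\pi_j)$ are obtained by attaching at each $\pi_i$ a loop which avoids $\pi_0,\dots,\pi_{i-1}$. So the sum of $\omega(\gamma)\e^{-\mu\tau(\gamma)}$ over these paths is
\[
Z_\pi(\mu)=\omega(\pi)\,\e^{-\mu j}\prod_{i\le j}g_i(\mu),
\]
where $g_i\ge1$ is the corresponding sum over loops. For $\mu\ge\lambda_*$ we have $1+|g_i'(\mu)|\le Y_0(\pi_i)$. If $j\le\delta n$, then \eqref{eq:animal} gives $|(\log Z_\pi)'|\le n/4$. Hence
\[
Z_\pi(\lambda_*)\le\e^{an/2}Z_\pi(\lambda_*+2a).
\]
So the paths of length $n$ whose loop erasure has at most $\delta n$ steps have $W_\omega$-weight at most
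\[
\e^{-an}\sum_{\pi:\ \tau(\pi)\le\delta n}\e^{\theta\cdot\Delta(\pi)}Z_\pi(\lambda_*)\le\e^{-an/2}\sum_{\gamma:\ \gamma_0=0}W_\omega(\gamma)\,\e^{-a\tau(\gamma)} .
\]
This is exponentially small.

\step4 Suppose instead that the loop erasure has more than $\delta n\ge km$ steps. Cut the path at its last visits to $\pi_m,\pi_{2m},\dots,\pi_{km}$. Each of the first $k$ pieces has length at least $m$. The paths from $z$ of length at least $m$ have total $w_0$-weight at most $Y_m(z)/m$, and all paths from $z$ have total $w_0$-weight at most $Y_0(z)$. Divide the weight of each piece by the corresponding bound. Summing from the last piece backwards, the normalized weights have total at most one. By \eqref{eq:animal} and the inequality of arithmetic and geometric means, the product of the bounds is
\[
Y_0(\pi_{km})\prod_{i<k}\frac{Y_m(\pi_{im})}m\le n\Big(\frac{Y_m^*(km+1)}{km}\Big)^k\le n\,\e^{-k}.
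\]
So these paths have total $w_0$-weight at most $n\e^{-k}$.

We have $W_\omega\le w_0\,\e^{(\theta-\theta_0)\cdot\Delta}$. Comparing Steps 3 and 4 with \eqref{eq:qlow} gives
\[
(\theta-\theta_0)\cdot v+\eps|\theta-\theta_0|\ge\delta/m\qquad\text{for every }\eps>0 .
\]
This proves \eqref{eq:speed}. \qed

\section{Proof of Theorem \ref{thm:cond}}\label{sec:cond}

By \eqref{eq:dich} and Theorem~\ref{thm:shape}(i), $\bar v$ is a nonzero exposed point of $\partial\Lambda(\theta)$. So Proposition~\ref{prop:key} gives part (i), and also part (ii) when $\alpha=1$.

It remains to treat $\alpha<1$ in the dissipative case. Then $\theta\in\partial K$, and \eqref{eq:tilt} holds. Let $\nu_n\le\e^{o(n)}W$ be the law of the conditioned path $\gamma$, and put $L=h(x_n)=n\,u\cdot v+o(n)$. Let $T$ be the first time at which the height is at least $L$. Let $S$ be the last time before $T$ at which the height is at most $0$. Then $\gamma[S,T]$ is a bridge with height in $[L,L+2)$.

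The end pieces $\gamma[0,S]$ and $\gamma[T,n]$ gain no height, so $W_\omega\le w$ on them. Given $S$, $\gamma_S$ and the bridge, their lengths are fixed, so the sum over each of them is at most one. There are polynomially many choices of $(S,\gamma_S)$. Hence the law of the bridge is bounded by $\e^{o(n)}W$.

Let $N\le n$ be the number of slabs of the bridge. By Proposition~\ref{prop:crit}, the height of a slab has an exponential moment under $Q$. As in the proof of Proposition~\ref{prop:key}, the bounds of Cram\'er and Hoeffding now apply. They show that, in probability, $N\,Q[h(\Delta)]=L+o(n)$, and that each slab $\beta$ occurs $NQ(\beta)+o(n)$ times. By part (i), $N/n\to\alpha/Q[\tau]$.

Finally, we show that for every $\delta>0$ the end pieces have radius at most $\delta n$, with probability tending to one. By Lemma~\ref{lem:killed}(b), outside an event of $\bP$-probability $Cn^d\e^{-\Gamma\delta n}$, we have $G_r(z)\le\e^{-c_0r}$ for all $|z|_\infty\le n$ and $r\ge\delta n$. Since $W_\omega(\tau=n)\le\e^{|\theta-\theta_*|n}$, the exceptional event contributes exponentially little when $\Gamma$ is large. Outside it, the sum over an end piece of radius greater than $\delta n$ is at most $C\e^{-c_0\delta n}$. The bridges have bounded total weight, by Lemma~\ref{lem:basic}(b). This proves the claim.

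When both end pieces have radius at most $\delta n$, the path and the bridge have the same cut times at heights between $\sqrt d\,\delta n$ and $L-\sqrt d\,\delta n$. Heights of cut times are $\rho$-separated, so the two lists of slabs differ in at most $C\delta n$ entries. Letting $\delta\to0$ completes the proof. \qed

\end{document}
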